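# ON A CONJECTURE OF O'GRADY ABOUT MODIFIED DIAGONALS OF HYPERKÄHLER VARIETIES

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a projective hyperkähler variety of dimension $2n$. O'Grady conjectured that the modified diagonal $\Gamma^{2n+1}$, for a suitable base point, is torsion in the Chow ring of $X^{2n+1}$. We prove this when $X$ has a Lagrangian fibration, with no restriction on the deformation type or on the singular fibres. It follows that the conjecture holds whenever the Picard number is at least $5$.

**1.** In what follows $X$ is a complex projective hyperkähler variety of dimension $2n$. All Chow groups and Picard groups have $\mathbb Q$-coefficients.

We multiply classes with independent parameters. If $z_i\in \mathrm{CH}(Y\times W_i)$, then $z_1\cdots z_m$ is the product of their pull-backs to $Y\times W_1\times\cdots\times W_m$, and $\int_Y$ is the push-forward along $Y$. Given $o\in X$, put $\gamma=[\Delta_X]-[X\times o]$, with the second factor as parameter. The modified diagonal is
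$$\Gamma^m(X,o)=\sum_{\emptyset\ne I\subset\{1,\dots,m\}}(-1)^{m-|I|}[\Delta_I]=\int_X\gamma^m\ \in \mathrm{CH}(X^m),$$
where $\Delta_I$ consists of the points whose coordinates in $I$ agree and whose other coordinates are $o$.

A *Lagrangian fibration* is a surjective morphism $\pi\colon X\to B=\mathbb P^n$ with connected fibres. It is flat, and its smooth fibres are Lagrangian abelian varieties [Ma1]. We write $U\subset B$ for the set of regular values and $\eta$ for the pull-back of the hyperplane class, and we fix an ample class $\theta$ on $X$.

**2.** *Theorem. — Suppose $X$ has a Lagrangian fibration. Then there is a point $o\in X$, with class proportional to $\eta^n\theta^n$, such that*

(i) *$\Gamma^m(X,o)=0$ for all $m\ge 2n+1$;*

(ii) *$([x]-[o])^{\times(n+1)}=0$ in $\mathrm{CH}_0(X^{n+1})$ for all $x\in X$.*

**3.** *Corollary. — Suppose $X$ has a non-zero divisor class that is isotropic for the Beauville–Bogomolov form, as is the case if its Picard number is at least $5$. Then $\Gamma^{2n+1}(X,o)=0$ for some $o\in X$.*

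**4.** *Remark.* O'Grady [OG] conjectured (i) for all $X$ and observed that the bound cannot be lowered. The conjecture is known for K3 surfaces [BV], for their Hilbert schemes [Vo], and for some other explicit varieties, such as generalized Kummer varieties [FTV]. Moonen and Yin [MY] proved the analogue for abelian schemes by comparing weights under multiplication maps. O'Grady expected their theorem to lead to the case of Lagrangian fibrations. The class of $o$ is the one studied by Lin [Li]. Our method does not reach varieties of Picard number one.

We combine the weight argument of [MY] with an expansion in graphs, as in Wick's formula. The error terms lie in singular fibres, and Proposition 7 is what controls them. The corollary uses the recent results recalled in point 11. The theorem needs them only if $\chi_{\rm top}(X)=0$, which happens for no known deformation type.

**5.** The following group scheme appears, in various degrees of generality, in [AF], [AR], [Ki] and [CKS]. We include a construction because we allow arbitrary fibres.

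*Lemma. — There is a smooth commutative group scheme $P\to B$ with connected fibres that acts on $X$ and makes $X_U$ a torsor. Write $L_b\subset P_b$ for the largest connected affine subgroup, $A_b=P_b/L_b$ and $g(b)=\dim A_b$.*

(i) *All stabilizers are affine, and $g(b)\ge n-1$ outside a closed subset of codimension at least $2$.*

(ii) *Let $V$ be the local system $H_1(P_u,\mathbb Q)$ on $U$. For a small ball $N$ around $b$ we have $H_1(P_b,\mathbb Q)=H^0(N\cap U,V)$.*

*Proof.* The symplectic form turns sections of $\Omega_B$ into vertical vector fields. By [Ma2] the sheaves $R^i\pi_*\mathcal O_X$ are locally free, and contraction with $\theta$ gives $\Omega_B\cong R^1\pi_*\mathcal O_X$. So a non-zero covector at $b$ gives a non-zero vector field on the scheme $X_b$. Hence the flows define an analytic immersion $\exp\colon\Omega_B\to \mathrm{Aut}_{X/B}$.

Let $M$ be the normalization of the closure of $\mathrm{Aut}^0_{X_U/U}$. It has dimension $2n$, so $\exp$ lifts to a local isomorphism $\Omega_B\to M$. In each fibre of the smooth locus of $M\to B$, take the connected component through the zero section. These components form a Zariski open subset $P$. All $\Omega_{B,b}$-orbits in $P_b$ are open, so $P$ is the image of $\exp$. Composition and inversion lift to $P$ by normality.

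An anti-affine subgroup of $P_b$ with a fixed point acts trivially on the connected scheme $X_b$, and is therefore trivial. So stabilizers are affine. The orbit of $x$ has dimension $\operatorname{rk}d\pi_x$, and a closed orbit has dimension $g(b)$. Now (i) follows from Sard's theorem.

As $\exp$ is a local isomorphism, $H_1(P_b,\mathbb Z)$ is the stalk of its kernel. This gives the inclusion $\subset$ in (ii). Conversely, identify $V$ with $R^1\pi_*\mathbb Q|_U$ by means of $\theta$. By the local invariant cycle theorem, a section of $V$ over $N\cap U$ comes from $H^1(\pi^{-1}N,\mathbb Q)$. Its image in $R^1\pi_*\mathcal O_X\cong\Omega_B$ extends it to $N$, and an integral multiple of this extension lies in $\ker(\exp)$. ∎

**6.** We shall use points with values in algebraically closed fields $k$ of finite transcendence degree over $\mathbb C$. Such a field is isomorphic to $\mathbb C$, so statements proved for complex points of all Lagrangian fibrations apply to them.

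Let $b\in B(k)$. The characters of $L_b$ define line bundles on $A_b$, which span a subspace $\mathfrak s_b\subset\mathrm{Pic}^0(A_b)$. For every $W$ we have
$$\mathrm{CH}(P_b\times W)=\mathrm{CH}(A_b\times W)/(\mathfrak s_b).\tag{1}$$
For $x\in X_b$, pull $\theta$ back along the orbit map $P_b\to X$. The symmetric part of the result is a class $\theta_b$ on $A_b$. It does not depend on $x$, since $X_b$ is connected, and it is ample, as one sees on a closed orbit. The antisymmetric part is an element
$$\varepsilon(x)\in\mathrm{Pic}^0(A_b)/\mathfrak s_b .$$
We call $x$ *central* if $\varepsilon(x)=0$.

We have $\varepsilon(px)=\varepsilon(x)+t_p^*\theta_b-\theta_b$, so every orbit contains a central point. The map $\varepsilon$ factors through $\mathrm{CH}_0(X_b)$. It commutes with specialization, because $P$ is smooth with connected fibres. The central points of a smooth fibre differ by torsion, and their class is proportional to $\theta^n|_{X_b}$ by [Be].

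**7.** *Proposition. — Any two central points of $X_b$ have the same class in $\mathrm{CH}_0(X_b)$.*

*Proof.* We may take $k=\mathbb C$. We may also take $n\ge2$, since singular fibres of elliptic K3 surfaces are connected unions of rational curves. Let $\Pi$ be a general plane through $b$. Choose a smooth projective surface $S\to\Pi$ and a finite group $\Sigma$ acting on it, with $S/\Sigma\to\Pi$ birational, such that:

- the pull-back of $P_U$ extends to a semi-abelian scheme $P'$ over $S$;
- $X$ has a generically central rational section $e$ over $S$;
- the fibre $F\subset S$ over $b$ is a curve with smooth components.

Then $F/\Sigma$ is connected and its components are rational.

(a) Specializing the rational map $P'\dashrightarrow X$, $p\mapsto pe$, gives an algebraic family of classes
$$\psi_s(p)\in \mathrm{CH}_0(X_b),\qquad s\in F,\ p\in P'_s .$$
The class $\psi_s(p)$ is that of the limit point along any arc through $p$ that meets the locus where the map is defined. Torsion translations act trivially on Chow groups of abelian varieties. So $\psi$ is invariant under $\Sigma$ and under torsion translations.

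Fix a general arc through $s$. By flatness, any $x\in X_b$ lifts to a section over a finite cover of the arc. Up to torsion this section has the form $pe$ with $p$ a section of $P'$, because the Néron model has finite component group. Hence, for every $s$, *the image of $\psi_s$ is the set of all classes of points of $X_b$.*

Let $R_s\subset P'_s$ be the largest connected algebraic subgroup whose translations preserve $\psi_s$. It contains the torus, so $J_s=P'_s/R_s$ is a quotient of the abelian part $A'_s$. Loci of rational equivalence are countable unions of subvarieties, so only countably many translations of $J_s$ preserve $\psi_s$.

(b) Define $\mathfrak s'_s\subset \mathrm{Pic}^0(A'_s)\cong A'_s\otimes\mathbb Q$ as in point 6, using the polarization. We claim that it preserves $\psi_s$.

Over an arc through $s$, take a regular Mumford model ([FC], Chapter III, and [Kü2]). Its special fibre is the quotient by a lattice of a bundle over $A'_s$ whose fibres are connected unions of toric varieties. The lattice acts on $A'_s$ by translations that span $\mathfrak s'_s$. As the model is regular, $\psi_s$ extends to its special fibre and is constant on rational curves. So these translations preserve $\psi_s$. Their rational multiples do as well, since translations act unipotently on $\mathrm{CH}_0(A'_s)$.

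(c) We show that $\dim J_s$ is constant, by a dimension count in the style of Roitman [Ro]. By the quotient theorem for chains of subvarieties ([Ko], IV.4), there is a unique maximal rational fibration of $J_s$ with connected fibres on which $\psi_s$ is constant. Its tangent distribution is invariant under all torsion translations, and hence constant. So its fibres are cosets of an abelian subvariety, which is zero by the definition of $R_s$. Thus $J_s$ is not covered by curves on which $\psi_s$ is constant.

By (a), some component of the locus $\psi_s(p)=\psi_{s'}(p')$ in $J_s\times J_{s'}$ dominates $J_s$. It must be generically finite over its image in $J_{s'}$. Hence $\dim J_s\le\dim J_{s'}$, and by symmetry we have equality.

Over a component of $F$, the closure of the generic $R_s$ preserves $\psi$. By equality of dimensions, its fibre at every $s$ has identity component $R_s$. So the $J_s$ form an abelian scheme up to isogeny over each component, and the spaces $H_1(J_s,\mathbb Q)$ form a $\Sigma$-equivariant local system on $F$.

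(d) We claim that this local system is equivariantly trivial. It extends to the preimage of a small ball $N\subset\Pi$ around $b$, and then descends to the complement of a curve in $N$. The monodromy there is generated by meridians of the branches of that curve. Such a meridian acts as an element $\sigma\in\Sigma$ acts on $H_1(J_s)$, where $\sigma$ fixes pointwise a curve $C$ above the branch and $s\in C\cap F$.

Let $s'$ be a general point of $C$, with image $b'$. The Néron property gives a homomorphism $P_{b'}\to P'_{s'}$ that is injective on $H_1$, and $\sigma$ fixes its image. Since $g(b')\ge n-1$, the map $\sigma-1$ has rank at most $1$ on $\operatorname{Lie}P'|_C$.

Suppose $E=(\sigma-1)J_s$ is non-zero. Then $E$ is an elliptic curve, and $\sigma$ preserves each of its cosets, with quotient $\mathbb P^1$. Being $\sigma$-invariant, $\psi_s$ is constant on these cosets. This contradicts the definition of $R_s$ and proves the claim.

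Thus $J_s$ is a fixed abelian variety $J$, up to isogeny. For $j\in J$, the family $s\mapsto\psi_s(j)$ is $\Sigma$-invariant. It is therefore constant, by the shape of $F/\Sigma$.

(e) Dualizing $A'_s\to J$ gives $J^\vee\to A'_s$. The pull-back of $P'_s$ to $J^\vee$ is an extension by a torus, whose extension classes span the image of $\mathfrak s'_s$ in $J\otimes\mathbb Q$. By (b) and (d), these classes lie in a countable set independent of $s$. So they are locally constant wherever the toric rank is constant, and together they span a finite-dimensional space.

Let $\tilde J$ be the extension of $J^\vee$ by a torus that corresponds to this space. It has no non-trivial characters. Hence, up to isogeny, $J^\vee\to A'_s$ has a unique lifting $\tilde J\to P'_s$. These liftings form a homomorphism of group schemes over a dense open subset of each component of $F$. It extends to the whole component by [FC], I.2.7, and its fibres are again liftings. By uniqueness they agree where components meet and are $\Sigma$-invariant.

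So $H_1(\tilde J)$ gives sections of $V$ over $N\cap U$. By [HL] and Lemma 5(ii), these lie in $H_1(P_b,\mathbb Q)$.

Fix an arc through $s$ as in (a). Let $h\colon P_b\to P'_s$ be the homomorphism given by the Néron property, and let $\bar h\colon A_b\to A'_s$ be the induced map. We have just shown that $\bar h(A_b)$ contains the image of $J^\vee$. Hence the kernel of
$$\bar h^*\colon A'_s\otimes\mathbb Q\cong\mathrm{Pic}^0(A'_s)\to \mathrm{Pic}^0(A_b)$$
maps to zero in $J\otimes\mathbb Q$. Moreover $\bar h^*\mathfrak s'_s=\mathfrak s_b$, because $h$ is injective on $H_1$.

Finally let $x$ be central, and write $[x]=\psi_s(p)$ as in (a). Then $\varepsilon(x)$ is the class of $\bar h^*(\bar p)$, where $\bar p$ is the image of $p$ in $A'_s$. So $\bar p\in\mathfrak s'_s+\ker\bar h^*$, and therefore $[x]=\psi_s(0)$. ∎

By specialization from smooth fibres, all central points of $X$ now have the same class in $\mathrm{CH}_0(X)$, proportional to $\eta^n\theta^n$. From here on $o$ is a central point.

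**8.** A *system* over $k$ consists of a smooth projective variety $Y\to B$, an action of a fibre power $G=P^\ell$ on $Y$, and finitely many $B$-morphisms $f\colon Y\to X$. We impose two conditions.

- Each $f$ is equivariant for the homomorphism $G\to P$ given by some $\varphi_f\in\mathbb Z^\ell$, called its *type*.
- The geometric generic orbit contains a *base point*, that is, a point at which all the $f$ take central values.

The second condition says that $\sum c_f\,\varepsilon(f(y))=0$ whenever $\sum c_f\varphi_f=0$. This is preserved by specialization. So every orbit contains a base point, and resolutions of invariant subvarieties are again systems.

Here resolutions are functorial, so that the action of $G$ lifts. The action also lifts to normalizations and to closures of graphs of equivariant rational maps. After a generically finite equivariant cover, we may therefore assume that given equivariant rational maps are morphisms. We may likewise assume that the generic base point is rational over the field of invariants and has connected stabilizer. We make such replacements freely.

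Rosenlicht's theorem on rational quotients and the localization sequence give:

(2) *A class on $Y\times W$ that vanishes on the geometric generic orbit is a sum of push-forwards from $Y'\times W$, with $Y'$ resolutions of proper invariant subvarieties.*

A class is *admissible of the first kind* if it is a linear combination of the $f^*\gamma$. It is *admissible of the second kind* if it is a linear combination of the $f^*\theta$. Consider the following statements, over all fields $k$.

- $\mathrm V(r)$: On any system $Y$, a product of more than $\dim Y$ admissible classes, at most $r$ of them of the first kind, is zero.
- $\mathrm O(r)$: If $Y$ is a single orbit, such a product with $\dim Y+1$ factors has integral zero.

The statement $\mathrm V(0)$ holds for dimension reasons.

**9.** *Lemma. — $\mathrm O(r)$ implies $\mathrm V(r)$.*

*Proof.* Let $Z$ be the image of $Y$ in $B$, and let $a(Y)$ be the dimension of the abelian quotient of the generic orbit. We use lexicographic induction on the pair $(\dim Z,\ \dim Y-a(Y))$.

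A connected group with a fixed point acts through an affine quotient. So $a(Y')=a(Y)$ for any invariant $Y'\subset Y$ that dominates $Z$, and proper invariant subvarieties have a smaller pair. By (2) and the projection formula, *the product depends only on the restrictions of its factors to the generic orbit.* Passing to the image of $Y$ under all the maps $f$ together, we may assume that their product is generically finite.

Suppose first that the generic orbit is not complete. Let $y$ be a base point in it and $L$ the largest connected affine subgroup of the acting group. By Borel's theorem $\overline{Ly}$ contains an $L$-fixed point $y'$, and $[y]=[y']$ in $\mathrm{CH}_0(\overline{Ly})$. Define $\rho(gy)=gy'$. Then $f$ and $f\circ\rho$ give the same classes on the generic orbit, and $f(y')$ is central. So we may replace each $f$ by $f\circ\rho$. The product is then pulled back from a proper invariant subvariety, and is zero.

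We may thus assume there is an invariant morphism $Y\to T$, with $T$ smooth projective of dimension $d$, whose generic fibre is an orbit and an abelian variety $A$. Let $g=\dim A$, and take a base point as origin. The symmetric part $\vartheta$ of $\sum f^*\theta$ is ample on $A$.

On $A^R$, call admissible the linear combinations of pull-backs of admissible classes, of one kind, under the maps $\sum n_jx_j$. They extend to admissible classes on a $G^R$-equivariant model $Y_R\to T$ of $A^R$. Take more than $d+Rg$ such classes $z_i$, at most $r$ of them of the first kind, and an arbitrary class $\xi$ on $A^R\times W$. Extend them to $Y_R$ and put
$$\langle\xi z_1z_2\cdots\rangle=\int_{Y_R}\xi z_1z_2\cdots .$$
By the induction hypothesis, this does not depend on the model or on the extensions. It is a multilinear function of the individual factors, with the following properties.

(a) Pulling all factors back by a non-singular integer matrix multiplies the bracket by the degree of that isogeny.

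(b) By [DM], each factor is a sum of components of weight $(w_1,\dots,w_R)$, on which multiplication by $N$ in the $j$th variable acts as $N^{w_j}$. Components of admissible classes are admissible, and those with $w_j=0$ do not involve $x_j$. By (a), only terms of total weight $(2g,\dots,2g)$ contribute.

(c) If the factors fall into blocks that involve disjoint sets of variables, we may integrate each block down to $T$ separately and multiply there. To see this, blow up $T$ so that the strict transforms of the models for the blocks are flat, and use their fibre product.

Let $\Phi=\xi z_1\cdots z_m$ on $A$, with $m>d+g$. It suffices to prove $\langle\Phi\rangle=0$, since $\xi$ may be the diagonal of $Y$. We first claim that
$$\Big\langle \Phi(x_1+\dots+x_g)\prod_{j=1}^g\vartheta(x_j)^{g-1}\Big\rangle=c\,\langle\Phi\rangle\quad\text{with } c>0.\tag{3}$$
This is trivial for $g=0$. Otherwise let $Q=\sum a_j\vartheta(x_j)$ with rational $a_j>0$. We can write $Q=\sum b_j\vartheta(u_j)$ for independent integral linear forms $u_j$ with $u_1=\sum x_j$. Then (a), (b) and (c) give
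$$\big\langle\Phi(u_1)\,Q^{g(g-1)}\big\rangle=\deg\big(Q^{g(g-1)}|_{u_1=0}\big)\cdot\langle\Phi\rangle .$$
Both sides are polynomials in the $a_j$, and comparing coefficients of $\prod a_j^{g-1}$ gives (3). The constant is positive because $\vartheta^{g-1}$ is a multiple of a curve that generates $A$.

Now expand the left side of (3) by weights. In a term that contributes, the factors of $\Phi$ have total weight $2$ in each $x_j$. Form a graph whose vertices are these $m+1$ factors. Each $x_j$ gives an edge joining the two factors that involve it, or a loop if there is only one. There are $g$ edges, so at least $m+1-g\ge d+2$ connected components are trees. At least $d+1$ of these trees do not contain $\xi$.

Consider such a tree, with $v$ edges. Together with the classes $\vartheta(x_j)^{g-1}$ of its edges, it is a block of $vg+1$ admissible factors on $A^v$. By $\mathrm O(r)$, its integral vanishes at the generic point of $T$, and so is supported over a divisor. A product of $d+1$ such classes, with independent parameters, is zero. Indeed, the small diagonal of $T^{d+2}$ pulls back to a class of dimension $-1$ on the product of $T$ with $d+1$ resolved divisors. We conclude by (c). ∎

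**10.** Write $D^{[j]}=D^j/j!$, with $D^{[j]}=0$ for $j<0$. Fix $r\ge1$, vectors $\varphi_1,\dots,\varphi_r\in\mathbb Z^\ell$ and rational numbers $a_1,\dots,a_\ell>0$.

For $b\in B(k)$, choose a central point $x\in X_b$ fixed by $L_b$. Let $u$ be the pull-back of $\gamma$ along the orbit map $A_b\to X$ of $x$. It has no component of weight $0$, because $[x]=[o]$. On $A=A_b^\ell$, of dimension $g$, put $\Theta=\sum a_j\mathrm{pr}_j^*\theta_b$ and $\mathfrak s=\sum\mathrm{pr}_j^*\mathfrak s_b$, and define
$$\tau_b=\frac1{\deg\Theta^{[g]}}\int_A\Theta^{[g+1-r]}\prod_{i=1}^r\varphi_i^*u\ \in\mathrm{CH}(X^r).$$

*Lemma. — Assume $\mathrm V(r-1)$.*

(i) *The integral is unchanged if a different $x$ is chosen for each factor, or if $\Theta$ is replaced by $\Theta+s$ with $s\in\mathfrak s$. If all classes $\tau_b$ vanish, then $\mathrm O(r)$ holds.*

(ii) *Let $E$ be a system of dimension $d$ for $P^\ell$, lying over $b$. Suppose it has maps $f_i$ of type $\varphi_i$, and maps $p_1,\dots,p_\ell$ whose types are the basis vectors. Let $D$ be an admissible divisor class whose pull-back to $P_b^\ell$, at a generic base point, is that of $\Theta$. Then*
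$$\int_E D^{[d+1-r]}\prod_i f_i^*\gamma=\deg(D^{[d]})\cdot\tau_b .$$

(iii) *The class $\tau_b$ does not depend on $b$.*

*Proof.* (i) Any $s\in\mathfrak s_b$ equals $t_\lambda^*\theta_b-\theta_b$ for some $\lambda\in A_b$, and then $\lambda x$ is central. So the elements of $\mathfrak s$ are admissible of the second kind, after we add maps to the system. By Proposition 7 and (1), changing $x$ changes $u$ by an element of the ideal $(\mathfrak s_b)$. By $\mathrm V(r-1)$, this does not affect the product. Next, $\Theta+s$ is a translate of $\Theta$, and translating back only changes the central points.

Consider now the situation of $\mathrm O(r)$, with a base point as origin. We may assume that exactly $r$ factors are of the first kind. Maps of type $0$ give the zero class, and the other maps send the origin to central points fixed by $L_b$.

Up to isogeny, all classes are pulled back from a quotient $A_b^{\ell'}$ of the orbit, where $\ell'$ is the rank of the span of the types. The integral is zero unless this quotient is an isogeny, so we may assume the orbit is $A_b^{\ell'}$. A divisor factor is then the sum of an element of $\mathfrak s$ and the class obtained from $\theta_b$ and a rational quadratic form. By polarization we may take all divisor factors equal, with positive definite form. After an isogeny the form is diagonal, and the integral is a multiple of some $\tau_b$.

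(ii) Because of the $p_j$, all stabilizers are affine. After a cover there is thus an equivariant morphism $\alpha\colon E\to A$ that sends the generic base point to $0$.

By Proposition 7, the classes $f_i^*\gamma$ and $\alpha^*\varphi_i^*u$ have the same pull-back to $P^\ell_b$. Every class on the generic orbit comes from $A$. So by (1) and (2), they differ by an element of the ideal $(\alpha^*\mathfrak s)$ and by push-forwards from proper invariant subvarieties. By $\mathrm V(r-1)$, we may replace the one by the other.

Write $D=\alpha^*\Theta+M$. By specialization, $M$ pulls back to zero along every orbit map. So $M$ is the sum of an element of $\alpha^*\mathfrak s$ and a combination of invariant divisors. The same holds for its restriction to any resolved invariant subvariety. By induction, $\alpha_*M^{[j]}$ is therefore a polynomial in elements of $\mathfrak s$, homogeneous of degree $j-(d-g)$.

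Let $\mu\in\mathbb Q$ be its value for $j=d-g$. By (i), the terms of positive degree contribute nothing to the integral, which therefore equals $\mu\deg(\Theta^{[g]})\,\tau_b$. Since $\mathfrak s$ is numerically trivial, we also have $\deg D^{[d]}=\mu\deg\Theta^{[g]}$.

(iii) Let $T\subset B$ be a line meeting $U$, and let $T'\to T$ be a finite cover over which $X$ has a central section. Use this section as origin. Let $Y\to T'$ be an equivariant model of the $\ell$th fibre power of $X_{T'}$, with projections $p_j$ and with maps $f_i$ given by the $\varphi_i$. Put $D=\sum a_jp_j^*\theta$.

Apply (ii) to the components of a fibre $Y_t$ above $b$, and add with multiplicities. This gives
$$\int_{Y_t}D^{[\ell n+1-r]}\prod_i f_i^*\gamma=c\,\tau_b ,$$
with $c>0$ independent of $t$. Pushing forward to $T$, we see that the $\tau_b$ for $b\in T$ are the fibres of a single class on $T\times X^r$. They are equal because $T\cong\mathbb P^1$. Any two points of $B$ are joined by a chain of two such lines. ∎

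For $r=1$ we have $\tau_b=0$, because $u$ has no component of weight $0$. So $\mathrm V(1)$ holds, and the lemma applies with $r=2$. Let
$$\tau\in\mathrm{CH}_1(X\times X)$$
be the class $\tau_b$ for $r=2$ and $\ell=a_1=\varphi_1=\varphi_2=1$. It is a non-zero multiple of $\int_X\eta^n\theta^{n-1}\gamma^2$.

**11.** On a compact hyperkähler manifold, a nef line bundle with non-zero isotropic class is semiample ([OA1]; see also [EM]). The base of the resulting fibration is $\mathbb P^n$ [OA2].

By [Ma4] and [Ri2], this has the following consequence. Let $D\neq0$ be an isotropic divisor class on $X$. Then there is a birational projective hyperkähler model $X'$, with a Lagrangian fibration, such that $D$ is carried to a multiple of $\eta'$ by the birational map composed with reflections in prime exceptional divisors.

Rieß [Ri1], [Ri2] realizes these operations by correspondences that are specializations of graphs of isomorphisms. They therefore give ring isomorphisms $\mathrm{CH}(X^m)\cong\mathrm{CH}(X'^m)$ compatible with projections and diagonals; see also [FTV].

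**12.** *Lemma. — We have $\tau=0$.*

*Proof.* If $g(b)=0$ for some $b$, this is immediate from Lemma 10(iii). That is the case when $\chi_{\rm top}(X)\ne0$. Indeed, a fibre with $g(b)>0$ carries a circle action without fixed points, and so has Euler characteristic $0$.

For the general case, we first show that every $D=\theta+c\eta$ satisfies
$$\int_X\eta^{n-1}D^{[n]}\gamma^2=\deg(\eta^{n-1}D^{[n+1]})\cdot\tau .\tag{4}$$
The terms involving $c$ agree by the definition of $\tau$, so we take $c=0$.

Let $Y\to T'$ be as in the proof of Lemma 10(iii), with $\ell=1$ and with maps $f_m$ given by $x\mapsto mx$. For $1\le w\le 2n$, choose a combination $\gamma_w=\sum c_mf_m^*\gamma$ with $\sum c_mm^v=\delta_{vw}$ for $1\le v\le2n$. On the generic fibre, $\gamma_w$ is the component of weight $w$ of $\gamma$. For an admissible divisor class $H$ that restricts to $\theta$ on the generic fibre, put
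$$\Psi_{ww'}=\int_YH^{[n]}\gamma_w\gamma_{w'}-\delta_{w1}\delta_{w'1}\deg(H^{[n+1]})\cdot\tau .$$

By (2) and $\mathrm V(1)$, this does not depend on the choice of the $\gamma_w$. It does not depend on $H$ either. Two choices differ by a combination of fibre components $E$. The derivative in the direction of $E$ vanishes by Lemma 10(ii), because the class $\tau_b$ for the types $m,m'$ is $mm'\tau$.

We may therefore compute $\Psi_{ww'}$ with $[2]^*H/4$ and $[2]^*\gamma_w/2^w$. As $[2]$ has degree $4^n$, we find $\Psi_{ww'}=2^{-w-w'}\Psi_{ww'}$. So $\Psi_{ww'}=0$. Taking $H=f_1^*\theta$ and summing over $w,w'$ gives (4).

By [Ma3], the triple $(X,\eta,\theta)$ is a specialization of one with Picard number $2$, and the vanishing of $\tau$ specializes. So assume the Picard number is $2$, and choose $c$ such that $D$ is isotropic. The Fujiki relation gives $\deg(\eta^{n-1}D^{n+1})=0$, so (4) reads
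$$\int_X\eta^{n-1}D^n\gamma^2=0 .$$
Apply the same conclusion to the variety $X'$ of point 11, on which the two isotropic classes exchange roles. The class $[o]$, being proportional to $\eta^nD^n$, is unchanged. We obtain $\int_XD^{n-1}\eta^n\gamma^2=0$. Since $\eta^{n+1}=0$, this says $\tau=0$. ∎

**13.** *Proof of the Theorem.* We prove $\mathrm V(r)$ by induction. Let $r\ge2$ and assume $\mathrm V(r-1)$. By Lemmas 9 and 10, it is enough to show that the classes $\tau_b$ vanish when $b$ is a geometric generic point of $B$.

The Chow motive of an abelian variety is the symmetric algebra on $h^1$; see [Kü1]. Given a polarization $\Theta$, a class $y$ of weight $1$, with parameters, therefore defines by contraction a derivation $\partial_y$. It lowers weights by $1$ and satisfies
$$\partial_y\Theta=y,\qquad \int\partial_y(\,\cdot\,)=0 .$$

Write $u=\sum_{w\ge1}u_w$ by weights, and put $z=\partial_{u_1}u$ on $A_b\cong X_b$. Central origins differ by torsion, so $z$ is Galois invariant. It therefore extends to a class $\mathcal Z\in\mathrm{CH}(X\times X^2)$. The value of $\mathcal Z$ at $o$ is the value of $z$ at the origin. This is a multiple of $\int\theta_b^{n-1}u_1u$, and hence of $\tau$. It vanishes by Lemma 12. So $\mathcal Z=\mathcal Z_*\gamma$, where $\mathcal Z$ acts as a correspondence on the parameter. Comparing weights gives
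$$\partial_{u_1}u_w=\mathcal Z_*u_{w-1}.\tag{5}$$

Now expand the integral defining $\tau_b$ by weights. The $r$ factors $\varphi_i^*u_{w_i}$ must have total weight $2r-2$. So one of them, say $y=\varphi_1^*u_1$, has weight $1$. Integration by parts gives
$$\int_A\Theta^{[g+1-r]}\,y\prod_{i>1}\varphi_i^*u_{w_i}=-\int_A\Theta^{[g+2-r]}\,\partial_y\Big(\prod_{i>1}\varphi_i^*u_{w_i}\Big).$$
Here $\partial_y\varphi_i^*u_w$ is a rational multiple of $\varphi_i^*\partial_{u_1}u_w$. By (5), each term on the right is the image under $\mathcal Z_*$ of an integral of $g+1$ admissible classes, only $r-1$ of them of the first kind. It vanishes by $\mathrm V(r-1)$. This proves $\mathrm V(r)$ for all $r$.

The variety $X$, with its identity map, is a system of dimension $2n$. Hence $\gamma^m=0$ for $m\ge2n+1$, which gives (i). A smooth fibre is a system of dimension $n$, so $\gamma^{n+1}$ vanishes on it. This gives (ii) for $x\in X_U$, and then for all $x$ by specialization. ∎

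**14.** *Proof of the Corollary.* An indefinite rational quadratic form of rank at least $5$ is isotropic, by Meyer's theorem. Given an isotropic class, point 11 provides a birational model $X'$ with a Lagrangian fibration. The correspondence attached to the birational map preserves diagonals and sends classes of points to classes of points. So the theorem for $X'$ gives the result for $X$. ∎

## References

[AF] D. Arinkin, R. Fedorov, *Partial Fourier–Mukai transform for integrable systems with applications to Hitchin fibration.* Duke Math. J. 165 (2016).

[AR] A. Abasheva, V. Rogov, *Shafarevich–Tate groups of holomorphic Lagrangian fibrations.* arXiv:2112.10921.

[Be] A. Beauville, *Sur l'anneau de Chow d'une variété abélienne.* Math. Ann. 273 (1986).

[BV] A. Beauville, C. Voisin, *On the Chow ring of a K3 surface.* J. Algebraic Geom. 13 (2004).

[CKS] M. A. de Cataldo, Y.-J. Kim, C. Schnell, *Meromorphic group actions and the support theorem for Lagrangian fibrations.* arXiv:2607.12312.

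[DM] C. Deninger, J. Murre, *Motivic decomposition of abelian schemes and the Fourier transform.* J. reine angew. Math. 422 (1991).

[EM] P. Engel, M. Mauri, *Hyperkähler SYZ conjecture.* arXiv:2610.12277.

[FC] G. Faltings, C.-L. Chai, *Degeneration of abelian varieties.* Springer, 1990.

[FTV] L. Fu, Z. Tian, C. Vial, *Motivic hyper-Kähler resolution conjecture, I: generalized Kummer varieties.* Geom. Topol. 23 (2019).

[HL] H. Hamm, Lê D. T., *Un théorème de Zariski du type de Lefschetz.* Ann. Sci. École Norm. Sup. 6 (1973).

[Ki] Y.-J. Kim, *The Néron model of a higher-dimensional Lagrangian fibration.* arXiv:2410.21193.

[Ko] J. Kollár, *Rational curves on algebraic varieties.* Springer, 1996.

[Kü1] K. Künnemann, *On the Chow motive of an abelian scheme.* In: Motives, Proc. Sympos. Pure Math. 55 (1994).

[Kü2] K. Künnemann, *Projective regular models for abelian varieties, semistable reduction, and the height pairing.* Duke Math. J. 95 (1998).

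[Li] H.-Y. Lin, *Lagrangian constant cycle subvarieties in Lagrangian fibrations.* arXiv:1510.01437.

[Ma1] D. Matsushita, *Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds.* Math. Res. Lett. 7 (2000).

[Ma2] D. Matsushita, *Higher direct images of dualizing sheaves of Lagrangian fibrations.* Amer. J. Math. 127 (2005).

[Ma3] D. Matsushita, *On deformations of Lagrangian fibrations.* In: K3 surfaces and their moduli, Birkhäuser, 2016.

[Ma4] D. Matsushita, *On isotropic divisors on irreducible symplectic manifolds.* Adv. Stud. Pure Math. 74 (2017).

[MY] B. Moonen, Q. Yin, *On a question of O'Grady about modified diagonals.* Preprint, 2013.

[OA1] OpenAI, *The strong hyperkähler SYZ conjecture.* Preprint, 2026, github.com/openai/math.

[OA2] OpenAI, *Projective-space bases of Lagrangian fibrations.* Preprint, 2026, github.com/openai/math. See also Y.-J. Kim, arXiv:2611.29056.

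[OG] K. G. O'Grady, *Computations with modified diagonals.* arXiv:1311.0757.

[Ri1] U. Rieß, *On the Chow ring of birational irreducible symplectic varieties.* Manuscripta Math. 145 (2014).

[Ri2] U. Rieß, *On Beauville's conjectural weak splitting property.* Int. Math. Res. Not. (2016).

[Ro] A. A. Roitman, *Rational equivalence of zero-dimensional cycles.* Mat. Sb. 89 (1972).

[Vo] C. Voisin, *Some new results on modified diagonals.* Geom. Topol. 19 (2015).
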